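# Ball packings of coadjoint orbits, and packing stability for all closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the symplectic ball packing problem for every coadjoint orbit of a compact Lie group other than $\mathbb{CP}^n$, the quadrics and $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$. The only obstructions are the Gromov width and the volume. We also prove packing stability for every closed symplectic manifold, in every dimension, with no rationality assumption and for balls of unequal sizes.

## 1. Introduction

Let $B(r)=\{z\in\mathbb C^n:\pi|z|^2\le r\}$. For a symplectic $2n$-manifold put $V(M)=\int_M\omega^n$, so that $V(B(r))=r^n$. A finite list $(r_i)$ of positive numbers **packs** $M$ if the balls $B(r_i)$ have pairwise disjoint symplectic embeddings in $M$. We call $M$ **$w$-flexible** if it is packed by every list satisfying
$$r_i<w\ \text{ for all } i,\qquad \sum r_i^n<V(M).$$

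Let $\mathcal O_\lambda$ be a coadjoint orbit of a compact connected Lie group. Give it the Kostant–Kirillov form, normalized as in [Pa], and set
$$w_\lambda=\min\{\langle\alpha^\vee,\lambda\rangle:\ \alpha^\vee\text{ a coroot},\ \langle\alpha^\vee,\lambda\rangle>0\}.$$

**Theorem A.** *Suppose $\mathcal O_\lambda$ has dimension $2n$ and is not biholomorphic to $\mathbb{CP}^n$, a quadric, or $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$. Then $(r_i)$ packs $\mathcal O_\lambda$ if and only if*
$$r_i<w_\lambda\ \text{ for all } i\qquad\text{and}\qquad\sum r_i^n<V(\mathcal O_\lambda).$$

In particular, the supremum of the fractions of the volume filled by $k$ equal balls is $\min(1,kw_\lambda^n/V(\mathcal O_\lambda))$ for every $k$.

**Theorem B.** *Every closed connected symplectic manifold is $\delta$-flexible for some $\delta>0$. In particular, it admits full packings by $k$ equal balls for all large $k$.*

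Both theorems rest on the following criterion.

**Theorem C.** *Let $X$ be a complex projective manifold of dimension $n\ge2$, and let $\omega$ be a Kähler form with class in $N^1(X)_{\mathbb R}$. Let $H$ be a big, globally generated line bundle such that $n-1$ general members of $|H|$ meet in a curve of positive genus. If $[\omega]-wH$ is pseudoeffective, then $(X,\omega)$ is $w$-flexible.*

### Previous results

*Coadjoint orbits.* The one-ball case of Theorem A is the formula for the Gromov width conjectured by Karshon and Tolman, who proved it for Grassmannians [KT]. Pabiniak [Pa] proved the lower bound for $U(n)$ and for most orbits of $SO(n)$. Caviedes Castro [CC] proved the upper bound. Fang, Littelmann and Pabiniak [FLP] proved the lower bound for rational orbits of all simple groups; see also [HL].

For several balls, Kaveh [Ka] obtained full packings of integral orbits by particular numbers of equal balls. The complete answer was known in dimension four, through work beginning with [Gr, MP, Bi1]. For $\mathbb{CP}^n$ with $n\geq 3$ it follows from OpenAI's recent proof [OA] of the Siegel–Yao conjecture [SY].

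In the three families excluded from Theorem A, rational curves through several points give further obstructions, such as Gromov's two-ball inequality. For quadrics and $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$ with $n\ge3$ we obtain $(w_\lambda/2)$-flexibility, but not the complete answer.

*Packing stability.* Biran [Bi2] proved stability for equal balls in closed rational 4-manifolds. Buse and Hind [BH] extended this to closed rational manifolds of any dimension. Buse, Hind and Opshtein [BHO] proved Theorem B in dimension four, and Edtmair [Ed] proved stability for compact 4-manifolds with smooth boundary. Kähler tori and hyperkähler manifolds are treated in [EV]. Stability can fail for open manifolds [CGH].

The general problem is posed in [CHLS, Problem 4]. For closed manifolds of dimension at least six it was open; see [Ed, §1.1]. Theorem B settles the closed case.

### Method and credit

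The use of convex rearrangements and a handle to redistribute area is due to [OA]. Lemmas 2 and 3 and Step 2 of Proposition 4 are versions of that argument, and we include proofs. Degenerating Fubini–Study forms along a valuation follows Kaveh [Ka] and Witt Nyström [WN]. Representing an irrational class by several Donaldson hypersurfaces is Opshtein's idea [Op]. Adjusting the volumes of pieces is the strategy of [BHO].

There are two new steps.

1. We put nearly the whole Newton–Okounkov body over a curve of positive genus, without losing width. This gives Theorem C.
2. We give an explicit inflation formula that fills any closed symplectic manifold by finitely many convex toric pieces whose volumes can be adjusted freely.

**Conventions.** Put $m=n-1$ and $\mathbb T=\mathbb R/\mathbb Z$. On $\mathbb C^m$ use $p_j=\pi|z_j|^2$ and $\theta_j\in\mathbb T$, so the standard form is $\sum dp_j\wedge d\theta_j$. Write $|p|=\sum p_j$ and $\triangle^m(r)=\{p\in\mathbb R^m_{\ge0}:|p|\le r\}$. Hamiltonian fields satisfy $\iota_{X_K}\omega=-dK$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. By Moser's argument on slightly larger balls, a packing persists under $C^\infty$-small changes of the form near the balls.

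## 2. Torus actions over a surface

Let $\Delta\subset\mathbb R^m$ be a compact convex body. Let $F$ be either $\mathbb T^m\times\Delta$ or, if $\Delta\subset\mathbb R^m_{\ge0}$, the domain $F_\Delta=p^{-1}(\Delta)\subset\mathbb C^m$. We regard functions on $\Delta$ as functions on $F$. Let $S$ be a compact connected oriented surface with one boundary circle.

A family $\alpha$ of 1-forms on $S$, parametrized by $F$, gives a closed form $\Omega_\alpha=\omega_F+d\alpha$ on $F\times S$. Write locally $\alpha=-K\,dx+u\,dy$. The horizontal space, meaning the $\Omega_\alpha$-orthogonal complement of the fibre, is spanned by $\partial_x+X_K$ and $\partial_y-X_u$. The value of $\Omega_\alpha$ on these vectors is the *curvature*
$$\partial_xu+\partial_yK+du(X_K).\tag{1}$$
So $\Omega_\alpha$ is symplectic if the curvature is positive.

Call $\alpha$ a **toric connection** if it depends on the point of $F$ only through $p$, and $d_S\alpha_p>0$ for every $p$. The last term of (1) then vanishes. The **area function** of $\alpha$ is $a(p)=\int_Sd_S\alpha_p$.

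Given a smooth function $a>0$, choose $0<\epsilon<\min a$. Attach an infinite cylinder to a copy of $S$ of area $\epsilon$. The resulting surface $\hat S$ is exhausted by subsurfaces $S(c)$ of area $c\geq\epsilon$. Put
$$W(F,a)=\{(z,y)\in F\times\hat S:\ y\in S(a(p(z)))\},$$
with the product form.

**Lemma 1.**

(a) *Suppose a free Hamiltonian $\mathbb T^m$-space has quotient $\Delta\times S$, and its moment map is the projection to $\Delta$. Then it is given by a toric connection, whose area function is the area of the reduced surfaces.*

(b) *A toric connection with area function $a$ gives a space symplectomorphic to $W(F,a)$.*

(c) *Suppose a toric connection is given near $\partial S\cup S'$, where $S'\subset\operatorname{int}S$ is a compact subsurface with connected complement. If Stokes' formula assigns positive area to that complement for every $p$, then the connection extends to $S$.*

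*Proof.* (a) The torus bundle is trivial. The difference between the symplectic form and $\sum dp_j\wedge d\theta_j$ is basic and closed. It therefore equals $d(\alpha+\sum f_j\,dp_j)$, with $\alpha$ a family of forms on $S$. The change of variables $\theta_j\mapsto\theta_j-f_j$ removes the $f_j$.

(b) Identify the surfaces $S(a(p))$ with $S$. The same change of variables shows that $W(F,a)$ is given by a toric connection.

Now let $\alpha,\alpha'$ have the same area function. Adding $d_Sf(p,\cdot)$ to $\alpha$ amounts to the rotation $\theta\mapsto\theta+\partial_pf$. So we may assume that $\alpha'-\alpha$ vanishes on $T\partial S$. The Moser field of the linear path from $\alpha$ to $\alpha'$ is horizontal, hence preserves $p$. It is also tangent to $F\times\partial S$. Its flow is the required map.

(c) Extend $\alpha$ arbitrarily. Choose a smooth family of area forms on the complement that agree with $d_S\alpha_p$ near its boundary and have the same integrals. Correct $\alpha$ by compactly supported primitives of the differences. ∎

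## 3. Packing over a surface with a handle

A **corner polytope** is a set $\Delta=\{p\in\mathbb R^m_{\ge0}:L_\nu(p)\le1\ \forall\nu\}$, where the $L_\nu$ are finitely many linear forms with strictly positive coefficients. Put $\Delta^\circ=\{p\in\Delta:L_\nu(p)<1\ \forall\nu\}$.

Fix a coordinate $s=p_j$, and denote the other coordinates by $y$. The slices of $\Delta$ are intervals $0\le s\le\ell(y)$. For a continuous convex function $f$ on $\Delta$, its increasing rearrangement along the slices is
$$R_jf(s,y)=\min_{0\le t\le\ell(y)-s}\max\{f(t,y),f(t+s,y)\}.$$
This function is continuous, equimeasurable with $f$, and nondecreasing in $s$. It is convex, being a partial minimum of a convex function. If $f$ is nondecreasing in another coordinate, so is $R_jf$.

Hence $R=R_m\cdots R_1$ produces functions that are nondecreasing in every coordinate. The operator $R$ preserves order and commutes with adding constants, so it is nonexpansive in the uniform norm.

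**Lemma 2** (cf. [OA]). *For every $\epsilon>0$ there is a Hamiltonian diffeomorphism $\psi$, generated with compact support in $F_{\Delta^\circ}$, such that $f\circ\psi\le Rf+\epsilon$ on $F_\Delta$.*

*Proof.* By composition it suffices to treat $R_j$. Fix a large integer $N$. The convex set
$$\mathcal C=\{t\in\mathbb R^N:\ t_N=0,\ 0\le t_i-t_{i+1}\le1/N\}$$
parametrizes the nested chains of intervals $I_i(t)=[t_i,t_i+i/N]\subset[0,1]$.

Slit the disc of area one to obtain the square $(0,1)^2$ with coordinates $(s,\theta)$. Choose successively smooth closed discs $E_i\subset(0,i/N)\times(0,1)$, of area greater than $(i-1)/N$, such that
$$E_i+([0,1/N]\times\{0\})\subset\operatorname{int}E_{i+1}.$$
A compactly supported Hamiltonian isotopy takes the concentric round discs of these areas to the $E_i$.

For $t\in\mathcal C$ and $0\le\tau\le1$, the curves $\partial E_i+(\tau t_i,0)$ are pairwise disjoint. Their motion is generated by the functions $-t_i\theta$, cut off near the curves. Concatenating, we obtain Hamiltonian isotopies, smooth in $t$, whose endpoints satisfy
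$$\psi_t(\{s\le(i-1)/N\})\subset\{s\in I_i(t)\}.\tag{2}$$

Fix a small $\eta>0$. For $y$ with $\ell(y)\ge\eta$, consider those $t\in\mathcal C$ for which
$$f(\cdot,y)<R_jf(i\ell(y)/N,y)+\epsilon/2\quad\text{on }\ell(y)I_i(t),\ \text{ for all }i.$$
They form a nonempty convex set, and the condition is open in $y$. A partition of unity therefore gives a smooth choice $t(y)$.

Choose a smooth function $\ell'$ with $\ell-\eta/2<\ell'<\ell$. Rescale the isotopy for $t(y)$ to the disc of area $\ell'(y)$. Run it until time $\chi(y)$, where the cutoff $\chi$ is $0$ for $\ell\le2\eta$ and $1$ for $\ell\ge3\eta$. The generating function is a compactly supported Hamiltonian on $F_{\Delta^\circ}$, and its flow preserves $y$.

For large $N$ and small $\eta$, the desired inequality follows from (2) and uniform continuity wherever $\ell\ge3\eta$ and $s\le(1-1/N)\ell'$. At every other point $s$ is close to $\ell(y)$. There $R_jf$ is within $\epsilon$ of the maximum of $f$ on the slice, so the inequality holds as well. ∎

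**Lemma 3** (cf. [OA]). *Let $h$ be continuous and concave on $\Delta$, with positive mean $\bar h$, and positive on $\Delta\setminus\Delta^\circ$. Then $R(G-h)<G$ for some continuous convex $G$.*

*Proof.* For $0<\kappa<1$, the contraction principle gives a continuous convex $G$ with $G=R(\kappa G-h)$. Its mean is $-\bar h/(1-\kappa)$, and its minimum is $G(0)$. Let $M=\max G$. If $M<0$, then $G-h<\kappa G-h$, and we are done.

Suppose $M\ge0$. Since $R$ preserves maxima, $M=\kappa G(p)-h(p)$ for some $p$. Then $h(p)\le0$, so $p\in\tau\Delta$, where $\tau<1$ depends only on $h$. Convexity gives $G(p)\le\tau M+(1-\tau)G(0)$. Hence
$$0\le(1-\kappa\tau)M\le\max|h|-\frac{\kappa(1-\tau)\bar h}{1-\kappa}.$$
This is impossible for $\kappa$ close to $1$. ∎

**Proposition 4.** *Let $Q\subset\mathbb R^m\times\mathbb R$ be a full-dimensional convex polytope. Let $\Delta_Q$ be its projection to $\mathbb R^m$, and let $A(p)$ be the length of its fibre over $p$. Suppose $\Delta_Q$ contains a translate of $\triangle^m(w)$.*

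*Let $S$ have positive genus, and give $\mathbb T^m\times\Delta_Q\times S$ a toric connection with area function $a\ge A$. Then its interior is packed by every list with $r_i<w$ and $\sum r_i^n<n!\operatorname{vol}Q$.*

*Proof.* **Step 1: moving the fibre to a corner.** Put $b_i(p)=(r_i-|p|)_+$. Its integral over $\mathbb R^m_{\geq 0}$ is $r_i^n/n!$. Fix $w'$ with $\max r_i<w'<w$. Translate $\Delta_Q$ into the interior of a large simplex $\Theta=\triangle^m(c)$, and identify $\mathbb T^m\times\Delta_Q$ with $F_{\Delta_Q}$.

The function $A$ is a minimum of affine functions, and we extend it to $\Theta$ as such. Write $\Delta_Q=\{d\ge0\}$, where $d$ is the minimum of affine functions defining the facets. For large $\Lambda$, the concave function $\tilde A=\min(A,\Lambda d)$ satisfies
$$\{\tilde A>0\}=\operatorname{int}\Delta_Q,\qquad\int\tilde A_+>\sum\int b_i.$$

Rearrange on $\Theta$ and set $A^*=-R(-\tilde A)$. This function is concave, nonincreasing in each coordinate, and equimeasurable with $\tilde A$. If $f<0$ on $v+\triangle^m(w')$, then $R_jf<0$ on the translate obtained by setting $v_j=0$. It follows that $A^*>0$ on $\triangle^m(w')$.

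The set $\{A^*>0\}$ is convex and closed under lowering coordinates, so it can be approximated from inside by corner polytopes. We thus find a corner polytope $\Delta$ and $\epsilon>0$ such that:

- $\triangle^m(r_i)\subset\Delta^\circ$ for all $i$;
- $A^*>2\epsilon$ on $\Delta$;
- $h:=A^*-2\epsilon-\sum b_i$ has positive integral over $\Delta$.

Choose a smooth $a'$ on $\Delta$ with $A^*-2\epsilon<a'<A^*-\epsilon$. Lemma 2 on $\Theta$ gives $\psi_0$ with $\tilde A\circ\psi_0\ge A^*-\epsilon$. Then $\psi_0\times\mathrm{id}$ embeds $W(F_\Delta,a')$ in the interior of $W(F_{\Delta_Q},a)$. By Lemma 1(b), it suffices to pack $F_{\Delta^\circ}\times S$ for one toric connection with area function $a'$.

**Step 2: using the handle.** Lemmas 3 and 2 on $\Delta$ give $G$ and $\psi$ with $(G-h)\circ\psi<G$. Approximate $G-h$, $G$ and $b_i$ by smooth functions $U$, $U'$ and $B_i>b_i$ of $p$. We can arrange, for some $\eta>0$, that
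$$U\circ\psi<U',\qquad\eta+U'-U+\sum B_i<a'.\tag{3}$$

Choose a nonseparating annulus $N=[0,1]_x\times\mathbb T_y\subset\operatorname{int}S$. By Lemma 1(c) there is a toric connection $\alpha_0$, with area function $a'$, that equals $\eta x\,dy$ near $N$.

Let $\phi_x$ be a Hamiltonian isotopy from the identity to $\psi^{-1}$, stationary near $x=0$ and $x=1$. Take its Hamiltonian $K_x$ to have compact support in $F_{\Delta^\circ}$. Let $\chi(x)$ be nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. On $N$ put
$$\alpha_1=-K\,dx+u\,dy,\qquad u=\eta x+\big[(1-\chi)U+\chi\,U'\circ\psi^{-1}\big]\circ\phi_x^{-1}.$$
By (1), the curvature is the derivative of $u$ along the isotopy. By (3), it is at least $\eta$. Near the two ends of $N$, the form $\alpha_1$ equals $(\eta x+U)dy$ and $(\eta x+U')dy$ respectively.

Choose disjoint discs $\{\pi|\zeta|^2\le1\}$ in $\operatorname{int}S\setminus N$, one for each ball. On the $i$-th disc put $\alpha_1=B_i(p)\,\pi|\zeta|^2d\theta_\zeta$. Near $\partial S$ put $\alpha_1=\alpha_0$. The rest of $S$ is connected, and by (3) Stokes' formula assigns it positive area. The construction of Lemma 1(c) extends $\alpha_1$ over it as a toric connection.

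Join $\alpha_0$ linearly to $\alpha_0-K\,dx$, and then linearly to $\alpha_1$. By (1), the curvature is constant along the first path and affine along the second, so it stays positive. The Moser field is horizontal and vanishes near $\partial S$. Outside a compact subset of $F_{\Delta^\circ}$ all the connections are toric, so there the field preserves $p$. It is therefore complete, and $\Omega_{\alpha_0}$ and $\Omega_{\alpha_1}$ are symplectomorphic on $F_{\Delta^\circ}\times S$.

Over the $i$-th disc, the coordinate $z_n=\sqrt{B_i(p)}\,\zeta$ identifies $\Omega_{\alpha_1}$ with the standard form on
$$\{z\in F_{\Delta^\circ},\ \pi|z_n|^2<B_i(p)\}.$$
This domain contains $B(r_i)$. ∎

## 4. Projective manifolds and coadjoint orbits

### Proof of Theorem C

Fix a list with $r_i<w$ and $\sum r_i^n<V(X)$. We prove a more precise statement:

> (∗) For every proper algebraic subset $Z\subset X$, the list packs $(X\setminus Z,\omega')$ for some Kähler form $\omega'$ on $X$ cohomologous to $\omega$.

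Theorem C then follows from Moser's theorem.

**The body.** Choose a rational $w'$ with $\max r_i<w'<w$. The class $[\omega]-w'H$ is big. So there is an ample $\mathbb Q$-divisor $L$ such that $[\omega]-L$ is ample, $L-w'H$ is big, and $L^n>\sum r_i^n$. Let $\kappa$ be a Kähler form in the class $[\omega]-L$.

Take general sections $\sigma_0,\dots,\sigma_m$ of $H$. By Bertini's theorem, the varieties $Y_j=\{\sigma_1=\dots=\sigma_j=0\}$ are smooth and irreducible. The curve $C=Y_m$ has positive genus and contains a point $c\notin Z\cup\{\sigma_0=0\}$.

Put $z_j=\sigma_j/\sigma_0$. Choose a rational function $y$ such that $(z_1,\dots,z_m,y)$ are local coordinates centred at $c$. For a nonzero section $s$ of a line bundle, let $\nu(s)\in\mathbb Z^n$ be the lexicographically least exponent in its Taylor series. This is the valuation of the flag $Y_1\supset\dots\supset Y_m\supset\{c\}$. Set
$$\Gamma_k=\nu(H^0(kL)\setminus0),\qquad Q_k=\tfrac1k\operatorname{conv}\Gamma_k.$$

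The polytopes $Q_k$ increase under divisibility of $k$. The closure of their union is the Newton–Okounkov body of $L$, which has volume $L^n/n!$ [LM, Theorem A]. Fix $k$ so divisible that:

- $kL$ is very ample and $kw'$ is an integer;
- $n!\operatorname{vol}Q_k>\sum r_i^n$;
- $k(L-w'H)$ has a nonzero section $s$.

The sections $s\sigma_j^{kw'}$, for $0\le j\le m$, show that the projection of $Q_k$ to $\mathbb R^m$ contains a translate of $\triangle^m(w')$.

Shrink $Q_k$ slightly to a polytope $Q\subset\operatorname{int}Q_k$. We keep $n!\operatorname{vol}Q>\sum r_i^n$, and we keep a translate of $\triangle^m(w'')$ in $\Delta_Q$ for some $w''>\max r_i$. Let $A$ be the fibre length of $Q$.

**The limit form.** Choose a basis $s_\beta$ of $H^0(kL)$ with $\nu(s_\beta)=\beta$, indexed by $\beta=(\gamma,j)\in\Gamma_k\subset\mathbb Z^m\times\mathbb Z$. Take a Zariski neighbourhood of $c$, disjoint from $Z\cup\{\sigma_0=0\}$, on which $kL$ is trivial and $(z,y)$ is étale. Let $C^\circ$ be its intersection with $C$.

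For $x\in C^\circ$ and small $z$, let $\iota(x,z)$ be the point near $x$ with coordinates $(z,y(x))$. The map $\iota$ is a holomorphic embedding near each compact subset of $C^\circ\times\{0\}$. We have
$$s_\beta(\iota(x,z))=f_\beta(x)z^\gamma+\text{lexicographically higher powers of }z.$$
Here $f_\beta$ is regular on $C^\circ$, and after scaling $f_\beta=y^j+O(y^{j+1})$ at $c$. For $T>0$ define
$$\Phi_T=\frac1k\log\sum_\beta T^{2j}|f_\beta(x)z^\gamma|^2,\qquad x\in C^\circ,\ z\in(\mathbb C^*)^m.$$

Call $x\in C^\circ$ *good* if no $f_\beta$ vanishes at $x$ and the vectors $(\gamma,\,y\,\partial_yf_\beta/f_\beta)$ affinely span $\mathbb C^n$ at $x$. These vectors tend to $\beta$ as $x\to c$. Goodness is a Zariski open condition, so all but finitely many points of $C$ are good.

Over the good points, $(x,z)\mapsto[f_\beta z^\gamma]$ is an immersion, so $dd^c\Phi_T$ is a $\mathbb T^m$-invariant Kähler form. Its moment map is $p_i=\partial\Phi_T/\partial\log|z_i|^2$. For each good $x$, this maps $(\mathbb C^*)^m/\mathbb T^m$ diffeomorphically onto the interior of the projection of $Q_k$.

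In the coordinate $\zeta=Ty$ near $c$, as $T\to\infty$,
$$\Phi_T\longrightarrow\frac1k\log\sum_\beta|z^\gamma\zeta^j|^2\quad\text{in }C^\infty_{\rm loc}((\mathbb C^*)^n).$$
The limit is a toric Kähler potential with moment image $\operatorname{int}Q_k$. Its $\mathbb T^m$-reduction at $p\in\Delta_Q$ is $\mathbb C^*$, with area greater than $A(p)$. By compactness, a sufficiently wide annulus with a thin sector removed has reduced area greater than $A(p)$ for all $p\in\Delta_Q$.

For a large $T$, now fixed, the same holds for the corresponding closed disc $D\subset C$, and $D$ consists of good points. Remove from $C$ an open disc that contains all the other-than-good points and misses $D$. This leaves a surface $S\supset D$ of positive genus.

By Lemma 1(a), the form $dd^c\Phi_T+\kappa|_S$ is given over $\Delta_Q$ by a toric connection with area function greater than $A$. By Proposition 4, the list packs
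$$\big(\operatorname{int}S\times(\mathbb C^*)^m,\ dd^c\Phi_T+\kappa|_S\big).$$

**Return to $X$.** Choose positive integers $e_1\gg\dots\gg e_m$. We require $\langle e,\gamma'\rangle>\langle e,\gamma\rangle$ whenever $\gamma$ occurs in $\Gamma_k$ and $\gamma'\in\mathbb Z^m_{\ge0}$ is lexicographically larger. For $t>0$ put
$$\omega_t=\kappa+\frac1kdd^c\log\sum_\beta T^{2j}t^{-2\langle e,\gamma\rangle}|s_\beta|^2,\qquad\iota_t(x,z)=\iota(x,t^{e_1}z_1,\dots,t^{e_m}z_m).$$
Each $\omega_t$ is a Kähler form on $X$ in the class $[\omega]$. For small $t$, the map $\iota_t$ embeds a neighbourhood of the packed balls in $X\setminus Z$. On that neighbourhood, $\iota_t^*\omega_t$ converges smoothly to $dd^c\Phi_T+\kappa|_S$ as $t\to0$. The packing persists for small $t$, which proves (∗). ∎

### Proof of Theorem A

The volume inequality is clearly necessary. The Gromov width is at most $w_\lambda$ by [CC]. That bound comes from a nonzero genus-zero Gromov–Witten invariant with a point constraint, so it passes from orbits of simple groups to their products. An embedded closed ball extends to a slightly larger one, so $r_i<w_\lambda$.

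For sufficiency, take $\lambda$ dominant. The orbit is a projective manifold $G_{\mathbb C}/P$, and its form is Kähler, with class
$$[\omega_\lambda]=\sum_\alpha\langle\alpha^\vee,\lambda\rangle H_\alpha.$$
Here $\alpha$ runs over the simple roots with $\langle\alpha^\vee,\lambda\rangle>0$, and $H_\alpha$ is the globally generated line bundle of the corresponding fundamental weight. The bundle $H=\sum H_\alpha$ is very ample, and $[\omega_\lambda]-w_\lambda H$ is nef. So Theorem C applies unless the curve sections of $H$ are rational.

A projective manifold with rational curve sections is a projective space, a quadric, or a $\mathbb{CP}^{n-1}$-bundle over $\mathbb{CP}^1$ [Fu, §§5, 12]. In the last case the fibration is equivariant, by Blanchard's lemma. Its base is then the flag variety of a simple factor of type $A_1$, so the orbit is $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$. These are exactly the excluded cases. ∎

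In the excluded cases with $n\ge3$, adjunction shows that $2H$ has curve sections of positive genus. These orbits are therefore $(w_\lambda/2)$-flexible.

### Convex toric pieces

**Corollary 5.** *Let $n\geq 2$. Suppose a bounded open convex set $P\subset\mathbb R^n$ contains a translate of $\operatorname{int}\triangle^n(3w)$. Then $\mathbb T^n\times P$ is $w$-flexible.*

*Proof.* Fix a list with $r_i<w$ and $\sum r_i^n<n!\operatorname{vol}P$, and a rational $w'\in(\max r_i,w)$. Choose a rational polytope $P'\subset P$ that contains a rational translate of $\triangle^n(3w')$ and has $n!\operatorname{vol}P'>\sum r_i^n$. Adding a small multiple of a suitable polytope, we may assume that its normal fan is smooth and refines the fan of $\mathbb{CP}^n$.

Let $(X,L)$ be the toric manifold and ample $\mathbb Q$-divisor of $P'$. Let $H$ be the pullback of $\mathcal O(3)$ under $X\to\mathbb{CP}^n$. Then $L-w'H$ is $\mathbb Q$-effective, and a smooth complete intersection of $n-1$ cubics has positive genus.

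Apply (∗) with $Z$ the toric boundary. The list packs $((\mathbb C^*)^n,dd^c\varphi')$, where $\varphi'$ is smooth and strictly plurisubharmonic. Up to a bounded function, $\varphi'$ is the support function of $P'$ evaluated at $(\log|z_i|^2)_i$.

Choose a polytope $P''\subset P$ with $P'\subset\operatorname{int}P''$. Put $\varphi=\log\sum_v\prod_i|z_i|^{2v_i}$, summing over the vertices $v$ of $P''$. Then $\varphi-\varphi'\to+\infty$ at infinity in $(\mathbb C^*)^n$.

For a large constant $c$, a regularized maximum $\tilde\varphi$ of $\varphi$ and $\varphi'+c$ is strictly plurisubharmonic. It equals $\varphi'+c$ near the balls, and it equals $\varphi$ outside a compact set. A compactly supported Moser isotopy identifies $dd^c\tilde\varphi$ with $dd^c\varphi$. Finally, $((\mathbb C^*)^n,dd^c\varphi)\cong\mathbb T^n\times\operatorname{int}P''$. ∎

## 5. Proof of Theorem B

The case $n=1$ follows from Moser's theorem. Let $(M,\omega)$ be closed and connected, with $n\ge2$.

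### 5.1 Hypersurfaces

**Lemma 6.** *There are Hermitian line bundles $L_1,\dots,L_b$ and real numbers $A_g>0$ with $[\omega]=\sum A_gc_1(L_g)$, with the following property. Each $L_g$ has $n+1$ transverse sections $s_i$, indexed by pairwise disjoint sets $\mathcal I_g$. The intersections $D_I=\bigcap_{i\in I}D_i$ of their zero sets are transverse and symplectic, and their intersection orientations are the symplectic ones. Moreover, $D_I$ is nonempty exactly when $|I|\le n$, and is connected when $|I|<n$.*

*Proof.* Fix a compatible almost complex structure $J$. For each large integer $k$, take a cube of side $2$ in the lattice $H^2(M;\mathbb Z)/\text{torsion}$ that contains $k[\omega]$ in its interior. Its vertices are the Chern classes of bundles $L_g$ with curvature $-2\pi i(k\omega+\beta_{g,k})$. The forms $\beta_{g,k}$ can be taken bounded in every $C^r$, independently of $k$. The class $[\omega]$ is a positive combination of these vertices.

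Rescale the metric by $k$. A sequence of sections $s$ is *asymptotically holomorphic* if $s$ and all its covariant derivatives are $O(1)$, while $\bar\partial s$ and all its covariant derivatives are $O(k^{-1/2})$. It is *uniformly transverse* if, for some fixed $\eta>0$, the derivative $\nabla s$ has a right inverse of norm at most $1/\eta$ wherever $|s|\le\eta$.

Direct sums of the $L_g$ are asymptotically very ample and locally splittable in the sense of [Au, §2]. By [Au, Theorem 1.1], every asymptotically holomorphic sequence of sections of such bundles has an arbitrarily $C^1$-small asymptotically holomorphic perturbation that is uniformly transverse.

Apply this to $(s_i)_{i\in I}$ for each $I$ in turn. Take each perturbation small enough to preserve the earlier conditions. For large $k$ the defining derivatives are uniformly surjective and nearly complex linear. This gives transversality, symplecticity and the orientations. For $|I|\le n$, the integral of $\omega^{n-|I|}$ over $D_I$ is $k^{|I|}(V(M)+o(1))$, so $D_I\neq\emptyset$.

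Connectedness follows from Donaldson's Lefschetz argument [Do]. Let $Y=D_I$ be connected, of dimension $2d\ge4$, and let $j\notin I$. Put $f=-\log|s_j|^2$ on $Y\setminus D_j$. At a critical point of $f$, the map $\nabla s_j|_{TY}$ is not surjective, so $|s_j|\geq\eta$.

The asymptotic holomorphicity bounds then give, for unit tangent vectors $v$ at that point,
$$\operatorname{Hess}f(v,v)+\operatorname{Hess}f(J_Yv,J_Yv)\ge c-O(k^{-1/2}).$$
Here $J_Y$ is an almost complex structure on $Y$ within $O(k^{-1/2})$ of $J$, and $c>0$ comes from the curvature. So a small Morse perturbation of $f$ has all indices at most $d$. Hence $Y$ is obtained from a neighbourhood of $Y\cap D_j$ by attaching handles of index at least $d\ge2$, and $Y\cap D_j$ is connected. ∎

The $D_i$ form a simple crossings symplectic divisor in the sense of [FMZ, Definition 2.1]. By [FMZ, Theorem 2.13], such a divisor has a *regularization*, a compatible system of standard tubular neighbourhoods, after a deformation of $\omega$ through cohomologous symplectic forms.

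By Moser's theorem we may therefore assume the following. There are neighbourhoods $N_i\supset D_i$ and functions $p_i:N_i\to[0,\epsilon)$ such that, for every $I$:

- $N_I=\bigcap_{i\in I}N_i$ is a bundle over $D_I$ whose fibre is the polydisc $\{\pi|z_i|^2<\epsilon,\ i\in I\}$, and $p_i=\pi|z_i|^2$;
- the Hamiltonian field $\xi_i$ of $p_i$ rotates $z_i$;
- for $l\notin I$, the set $N_I\cap N_l$ is a union of fibres, and $p_l$ is constant on each of them.

### 5.2 An inflation formula

For $j,l\in\mathcal I_g$, consider the closed forms $\vartheta_{jl}=\frac1{2\pi}d\arg(s_j/s_l)$ on $M\setminus(D_j\cup D_l)$. They satisfy the cocycle identity $\vartheta_{jl}+\vartheta_{ll'}=\vartheta_{jl'}$.

We first make them invariant. On $N_i$, such a form $\vartheta$ differs from its average under the circle action by $dh$, where
$$h=-\int_0^1(1-t)\,(\exp t\xi_i)^*\big(\vartheta(\xi_i)\big)\,dt.$$
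Replace $\vartheta$ by $\vartheta-d(\chi(p_i)h)$, where $\chi$ is a cutoff equal to $1$ near $0$. This operation is linear, so it preserves the cocycle identity. It also preserves invariance under the other circle actions, because the actions commute and preserve the functions $p_l$.

Do this for each $i$, and then shrink $\epsilon$. Now $\vartheta_{jl}(\xi_i)$ is constant along each orbit, and so equals its period:
$$\vartheta_{jl}(\xi_i)=\delta_{ij}-\delta_{il}\quad\text{on }N_i.\tag{4}$$

Choose a smooth nondecreasing function $u:[0,\epsilon)\to[0,1]$. We require $u=0$ near $0$, $u=1$ on $[\epsilon/2,\epsilon)$, and $u'>0$ wherever $0<u<1$. Extend $u_i=u(p_i)$ by $1$ to all of $M$. For $i\in\mathcal I_g$ put
$$q_i=\frac{A_gu_i}{U_g},\qquad U_g=\sum_{j\in\mathcal I_g}u_j.$$
No point lies in $n+1$ of the $N_i$, so $U_g\ge1$. Near any point, choose indices $l(g)\in\mathcal I_g$ such that the point is not on $D_{l(g)}$, and define
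$$\sigma=\sum_g\sum_{j\in\mathcal I_g}dq_j\wedge\vartheta_{j\,l(g)}.$$
This does not depend on the choices, since $\sum_{j\in\mathcal I_g}dq_j=0$. It is smooth, since $q_j$ vanishes near $D_j$. It is clearly closed.

**Lemma 7.** *For $0<\eta\le1$, the form $\omega_\eta=\eta\omega+(1-\eta)\sigma$ is symplectic and cohomologous to $\omega$. Hence $(M,\omega_\eta)\cong(M,\omega)$.*

*Proof.* Glue the flat connections on $L_g$ defined by the frames $s_j/|s_j|$, using the partition of unity $q_j/A_g$. The resulting Chern form is $A_g^{-1}\sum_j dq_j\wedge\vartheta_{jl}$, with the original forms $\vartheta_{jl}$. Averaging changed $\vartheta_{jl}$ by $dh_{jl}$ for a cocycle of functions $h_{jl}$. This changes the sum by $-d(\sum_jh_{jl}\,dq_j)$, and the 1-form in parentheses is globally defined. Thus $[\sigma]=\sum A_gc_1(L_g)=[\omega]$.

By (4), we have $\iota_{\xi_i}\sigma=-dq_i$ on $N_i$. So on $N_i$,
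$$\iota_{\xi_i}\omega_\eta=-d\mu_i,\qquad\mu_i=\eta p_i+(1-\eta)q_i.$$

Fix a point, and let $I$ be the set of $i$ with $0<p_i<\epsilon$ there. Nearby, every $q_j$ is a function of $p_I=(p_i)_{i\in I}$, and the $dp_i$ with $i\in I$ are linearly independent. The matrix $\partial q_I/\partial p_I$ is block diagonal, with entries
$$\frac{\partial q_i}{\partial p_j}=\frac{A_gu'(p_j)}{U_g}\Big(\delta_{ij}-\frac{u_i}{U_g}\Big),\qquad i,j\in I\cap\mathcal I_g.$$
In each column, the diagonal entry is at least the sum of the absolute values of the other entries. So $\partial\mu_I/\partial p_I$ is strictly diagonally dominant, and hence invertible.

Let $v\in\ker\omega_\eta$. Then $d\mu_I(v)=0$, so $dp_I(v)=0$, and so $dq_j(v)=0$ for all $j$. Therefore $\iota_v\sigma$ is a combination of the $dp_i$ with $i\in I$. The same then holds for $\iota_v\omega$, which means $v=\sum_{i\in I}c_i\xi_i$. Now $0=\iota_v\omega_\eta=-\sum c_i\,d\mu_i$ forces $v=0$. ∎

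### 5.3 Convex pieces with adjustable volumes

A **corner** is a point $x\in D_I$ with $|I|=n$. Let $N_x$ be the component of $N_I$ containing $x$. On $N_x$ we have $u_l=1$ for all $l\notin I$. Let
$$O_x=\{0<u_i<1\text{ for all }i\in I\}\subset N_x.$$

Write $I_g=I\cap\mathcal I_g$. Solving for the $u_i$ gives
$$u_i=\frac{(n+1-|I_g|)\,q_i}{A_g-\sum_{j\in I_g}q_j},\qquad i\in I_g.$$
So $q_I$ maps $O_x/\mathbb T^n$ diffeomorphically onto the open convex polytope
$$\Omega_x=\{q\in\mathbb R^I_{>0}:\ q_i<\ell_i(q)\ \forall i\},\qquad\ell_i(q)=\frac{A_g-\sum_{j\in I_g\setminus\{i\}}q_j}{n+2-|I_g|}\quad(i\in I_g).$$

The form $\sigma$ lies in the ideal generated by the $du_i$. Hence $\sigma^n$ vanishes outside the sets $O_x$. The argument of Lemma 1(a) gives $(O_x,\sigma)\cong\mathbb T^n\times\Omega_x$. Also $\sigma^n=\lim_{\eta\to0}\omega_\eta^n\ge0$. Therefore
$$V(M)=\sum_xn!\operatorname{vol}\Omega_x.\tag{5}$$

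To move volume between corners we use the connected surfaces $D_J$ with $|J|=n-1$. Let $\mathcal G$ be the bipartite graph whose vertices are the corners $x$ and these sets $J$. Join $x$ to $J$ when $x\in D_J$. Two sets $J$ that differ in one element share a corner, by Lemma 6. So $\mathcal G$ is connected.

Put $\rho=\min_gA_g/(4n+8)$. Give each edge a parameter $\tau_{xJ}\in[\rho/2,3\rho/2]$. For $x\in D_I$ and $J=I\setminus\{i\}$, the function $\ell_i$ depends only on $q_J$. Set
$$\ell^\tau_{xJ}(q_J)=\ell_i(q_J)-\tau_{xJ}(1-|q_J|/\rho).$$
On the open simplex $\Sigma_J=\{q_J\in\mathbb R^J_{>0}:|q_J|<\rho\}$ we have $\ell_i>4\rho$, and hence $\ell^\tau_{xJ}>2\rho$. Define open convex polytopes
$$P_x=\{q\in\Omega_x:\ q_i<\ell^\tau_{x,I\setminus\{i\}}(q_{I\setminus\{i\}})\ \ \forall i\in I\},$$
$$P_J=\Big\{(q_J,s):\ q_J\in\Sigma_J,\ \ 0<s<(1-|q_J|/\rho)\sum_{x\in D_J}\tau_{xJ}\Big\}.$$

Each of these contains $\operatorname{int}\triangle^n(\rho/2)$. The polytope $P_x$ is obtained from $\Omega_x$ by removing $n$ disjoint simplices. The volumes $V_v=n!\operatorname{vol}P_v$ are therefore
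$$V_x=n!\operatorname{vol}\Omega_x-\rho^{n-1}\sum_J\tau_{xJ},\qquad V_J=\rho^{n-1}\sum_x\tau_{xJ}.\tag{6}$$
By (5), they add up to $V(M)$.

**Lemma 8.** *For each vertex $v$ of $\mathcal G$, let $P'_v$ be an open convex set with closure in $P_v$. Then the spaces $\mathbb T^n\times P'_v$ embed disjointly in $(M,\omega)$.*

*Proof.* We embed them in $(M,\omega_\eta)$ for small $\eta$, inside disjoint sets $E_v$ that do not depend on $\eta$. Put
$$E_x=O_x\cap\{q_I\in P_x\},$$
$$E_J=\big(N_J\cap\{q_J\in\Sigma_J\}\big)\setminus\bigcup_{x\in D_J}\big(N_x\cap\{q_i\le\ell^\tau_{xJ}\}\big).$$
In the last union, $i$ is the index with $x\in D_{J\cup\{i\}}$.

By construction, $E_x$ is disjoint from the other sets. For $J\ne J'$, the sets $E_J$ and $E_{J'}$ could meet only in some $N_x$ with $I=J\cup J'$. There the index $i\in J'\setminus J$ has $q_i>2\rho$ on $E_J$, and $q_i<\rho$ on $E_{J'}$. So all the sets $E_v$ are disjoint.

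*Corners.* As $\eta\to0$, the moment map $\mu_I$ converges smoothly to $q_I$. For small $\eta$ it therefore has a smooth inverse branch $P'_x\to E_x/\mathbb T^n$. The part of $(M,\omega_\eta)$ over this branch is $\mathbb T^n\times P'_x$.

*Surfaces.* Fix the values $u_l$ for $l\notin J$. Each $q_J\in\Sigma_J$ then comes from exactly one $u_J\in(0,1)^J$, namely
$$u_j=q_j\,\frac{\sum_{l\in\mathcal I_g\setminus J}u_l}{A_g-\sum_{l\in\mathcal I_g\cap J}q_l},\qquad j\in J\cap\mathcal I_g.$$
So $q_J$ and the bundle projection identify $(N_J\cap\{q_J\in\Sigma_J\})/\mathbb T^m$ with $\Sigma_J\times D_J$.

It follows that $E_J/\mathbb T^m\to\Sigma_J$ is a trivial bundle. Its fibre is the connected surface obtained from $D_J$ by removing one closed disc around each corner.

Next to the corner $x$, the fibre contains the annulus $\ell^\tau_{xJ}<q_i<\ell_i$. On this annulus $\sigma$ induces the form $dq_i\wedge d\theta_i$, of area $\tau_{xJ}(1-|q_J|/\rho)$. Elsewhere it induces zero. So the total area of the fibre is the height of $P_J$ over $q_J$.

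Choose compact convex sets $K'\subset\operatorname{int}K$ and $K\subset\Sigma_J$, with $K'$ containing the projection of $P'_J$. Trivialize the bundle over $K$, including the boundary circles of the fibres. Since the fibre is connected, it contains a closed disc $S$ that carries all but an arbitrarily small part of the area, simultaneously for all $q_J\in K$.

As $\eta\to0$, the map $\mu_J$ converges smoothly to the projection $K\times S\to K$. For small $\eta$, the map $(\mu_J,\mathrm{pr}_S)$ therefore identifies a subset of $K\times S$ with $K'\times S$. The reduced areas $a_\eta$ of $\omega_\eta$ converge uniformly to the $\sigma$-areas of $S$.

By Lemma 1(a) and (b), with $\hat S=\mathbb C$, the set $E_J$ contains
$$\mathbb T^n\times\{(q,s):\ q\in K',\ 0<s<a_\eta(q)\}.$$
For $S$ large enough and $\eta$ small enough, this contains $\mathbb T^n\times P'_J$. Lemma 7 completes the proof. ∎

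### 5.4 Distributing the balls

Let $\nu$ be the number of vertices of $\mathcal G$, and put
$$\delta=\rho\,\min\{1/6,\ (2\nu)^{-1/n}\}.$$
Take a list with $r_i<\delta$ and $Y:=\sum r_i^n<V(M)$. Let $V_v^0$ be the volumes (6) when every $\tau_{xJ}$ equals $\rho$. Put $Y_v=V_v^0\,Y/V(M)$, so that $Y_v<V_v^0$ and $\sum Y_v=Y$.

Partition $[0,Y)$ in two ways: into intervals of lengths $r_i^n$, and into intervals of lengths $Y_v$. Assign each ball to the vertex whose interval contains the left endpoint of the ball's interval. The total volume $Y'_v$ assigned to $v$ satisfies
$$|Y'_v-Y_v|<\delta^n,\qquad\sum_v(Y'_v-Y_v)=0.$$

By (6), changing one parameter $\tau_{xJ}$ by $t$ transfers volume $\rho^{n-1}t$ along that edge. Using a spanning tree of $\mathcal G$, we can therefore arrange
$$V_v=V_v^0+Y'_v-Y_v>Y'_v\quad\text{for all }v.$$
Each parameter changes by at most $\nu\delta^n/\rho^{n-1}\le\rho/2$, so it stays in the allowed interval.

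By Corollary 5, each $\mathbb T^n\times P_v$ is $(\rho/6)$-flexible. It is therefore packed by the balls assigned to $v$. These balls are compact, so they lie in $\mathbb T^n\times P'_v$ for some $P'_v$ as in Lemma 8. That lemma embeds all the balls disjointly in $(M,\omega)$. Hence $M$ is $\delta$-flexible. ∎

## References

- [Au] D. Auroux, *Estimated transversality in symplectic geometry and projective maps*, in Symplectic Geometry and Mirror Symmetry, World Scientific, 2001; arXiv:math/0010052.
- [Bi1] P. Biran, *Symplectic packing in dimension 4*, Geom. Funct. Anal. 7 (1997).
- [Bi2] P. Biran, *A stability property of symplectic packing*, Invent. Math. 136 (1999).
- [BH] O. Buse, R. Hind, *Ellipsoid embeddings and symplectic packing stability*, Compos. Math. 149 (2013).
- [BHO] O. Buse, R. Hind, E. Opshtein, *Packing stability for symplectic four-manifolds*, Trans. Amer. Math. Soc. 368 (2016).
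- [CC] A. Caviedes Castro, *Upper bound for the Gromov width of coadjoint orbits of compact Lie groups*, J. Lie Theory 26 (2016).
- [CGH] D. Cristofaro-Gardiner, R. Hind, *Boundaries of open symplectic manifolds and the failure of packing stability*, arXiv:2307.01140.
- [CHLS] K. Cieliebak, H. Hofer, J. Latschev, F. Schlenk, *Quantitative symplectic geometry*, MSRI Publ. 54 (2007).
- [Do] S. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).
- [Ed] O. Edtmair, *Packing stability and the subleading asymptotics of symplectic Weyl laws*, arXiv:2509.15390.
- [EV] M. Entov, M. Verbitsky, *Unobstructed symplectic packing by ellipsoids for tori and hyperkähler manifolds*, arXiv:1704.00636.
- [FLP] X. Fang, P. Littelmann, M. Pabiniak, *Simplices in Newton–Okounkov bodies and the Gromov width of coadjoint orbits*, Bull. London Math. Soc. 50 (2018).
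- [FMZ] M. Farajzadeh Tehrani, M. McLean, A. Zinger, *Normal crossings singularities for symplectic topology*, Adv. Math. 339 (2018).
- [Fu] T. Fujita, *Classification Theories of Polarized Varieties*, Cambridge Univ. Press, 1990.
- [Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).
- [HL] B. Hoffman, J. Lane, *Stratified gradient Hamiltonian vector fields and collective integrable systems*, arXiv:2008.13656.
- [Ka] K. Kaveh, *Toric degenerations and symplectic geometry of smooth projective varieties*, J. London Math. Soc. 99 (2019).
- [KT] Y. Karshon, S. Tolman, *The Gromov width of complex Grassmannians*, Algebr. Geom. Topol. 5 (2005).
- [LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [MP] D. McDuff, L. Polterovich, *Symplectic packings and algebraic geometry*, Invent. Math. 115 (1994).
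- [OA] OpenAI, *Symplectic ball packings in higher dimensions*, preprint, September 2026, github.com/openai/math.
- [Op] E. Opshtein, *Singular polarizations and ellipsoid packings*, Int. Math. Res. Not. (2013).
- [Pa] M. Pabiniak, *Gromov width of non-regular coadjoint orbits of $U(n)$, $SO(2n)$ and $SO(2n+1)$*, Math. Res. Lett. 21 (2014).
- [SY] K. Siegel, Y. Yao, *On symplectic packing problems in higher dimensions*, arXiv:2312.13224.
- [WN] D. Witt Nyström, *Okounkov bodies and the Kähler geometry of projective manifolds*, arXiv:1510.00510.
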